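\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\p{\partial}
\def\la{\lambda}
\def\La{\Lambda}
\def\ve{\varepsilon}
\def\O{\Omega}
\def\ka{\kappa}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{On the $L^p$ boundedness of Bergman projections\\ on convex domains of infinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}\medskip
The Bergman projection of a smoothly bounded convex domain of finite type is known to be bounded on $L^p$ for $1<p<\infty$. We determine what happens when the type condition is dropped. On every bounded convex domain in $\C^2$ with $C^1$ boundary, the Bergman projection is bounded on $L^p$ for all $1<p<\infty$. This is false for some bounded convex domain in $\C^2$ with corners, and it is false for some bounded convex domain with $C^\infty$ boundary in each $\C^n$, $n\ge3$. The positive result rests on a weighted Green function estimate for a degenerate elliptic operator, made one frequency shell at a time.

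\medskip
{\bf Keywords:} Bergman projection, convex domain, infinite type, degenerate elliptic operator, Green function, weighted estimate

\medskip
{\bf Mathematics Subject Classification:} 32A25, 32A36, 32W05, 35J70

\section{Introduction}

In [20], Ruan, Witt and Yin derived weighted $W^{2,p}$ estimates for the degenerate elliptic operator $\p_t^2+t^m\Delta$ from the Green function of its partial Fourier transform. Here we adapt their method to degeneracies of arbitrary, possibly infinite, order, and apply it to the Bergman projection
$$
P_\O f(Z)=\int_\O K_\O(Z,W)f(W)\,dV(W)\eqno(1.1)
$$
of a convex domain $\O\subset\C^n$. Recall that $P_\O$ is the orthogonal projection of $L^2(\O)$ onto the subspace $A^2(\O)$ of holomorphic functions, and $K_\O$ is the Bergman kernel. The question is whether convexity, with no finite type assumption, makes $P_\O$ bounded on $L^p(\O)$ for all $1<p<\infty$. To our knowledge this has remained open for smoothly bounded domains in every dimension $n\ge2$. Put
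$$
\ka_\O(Z)=K_\O(Z,Z),\qquad M_\ve(\O,Z)=\ka_\O(Z)^{-\ve}\int_\O|K_\O(Z,W)|\,\ka_\O(W)^\ve\,dV(W).\eqno(1.2)
$$
We prove the following two theorems.

\medskip
{\bf Theorem 1.1.} {\it Let $\O\subset\C^2$ be a bounded convex domain with $C^1$ boundary. Then $\sup_{Z\in\O}M_\ve(\O,Z)<\infty$ for $0<\ve<\frac18$. Consequently $P_\O$, and also the operator with kernel $|K_\O|$, is bounded on $L^p(\O)$ for every $1<p<\infty$.}

\medskip
{\bf Theorem 1.2.} {\it (i) There are a bounded convex domain $\O\subset\C^2$, a function $f\in L^\infty(\O)$ and an exponent $p<\infty$ such that $P_\O f\notin L^p(\O)$.

(ii) For each $n\ge3$ there is a bounded convex domain $\O\subset\C^n$ with $C^\infty$ boundary, strongly convex except at one point, such that $P_\O$ is unbounded on $L^p(\O)$ for $p\ge\frac{3n-2}{n-2}$ and for $1<p\le\frac{3n-2}{2n}$.}

\medskip
{\bf Remark 1.1.} {\it The boundary in Theorem 1.1 may be exponentially flat and may contain analytic discs. Theorem 1.2 shows that neither the $C^1$ assumption nor the restriction to $\C^2$ can be removed. The exponents $p=1$ and $p=\infty$ are excluded already for the ball.}

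\medskip
{\bf Remark 1.2.} {\it For the model domains $\{\Im w>F(z)\}\subset\C^2$ with $F$ convex and not affine, we obtain an $L^p$ bound that depends on $p$ alone (Theorem 4.1). This covers the convex tube domains of infinite type whose kernels were studied in [10].}

\medskip
{\bf Remark 1.3.} {\it By [6], the Bergman projection of a smoothly bounded convex domain preserves all $L^2$ Sobolev spaces of nonnegative order. Theorem 1.2(ii) shows that this property does not imply $L^p$ regularity, even for convex domains.}

\medskip
{\bf Remark 1.4.} {\it We do not determine the exact range of $p$ for convex domains with $n\ge3$, and we do not treat the Szeg\H{o} projection.}

\medskip
For strongly pseudoconvex domains, the $L^p$ boundedness of (1.1) is due to Phong and Stein [18], and Lanzani and Stein [14] reduced the required smoothness to $C^2$. For pseudoconvex domains of finite type in $\C^2$ it follows from the work of Nagel, Rosay, Stein and Wainger [17] and McNeal [15]. The results closest to Theorem 1.1 are those of McNeal [15] and McNeal and Stein [16] on convex domains of finite type. These proofs use a doubling geometry on the boundary, which is lost at points of infinite type. In the negative direction, $L^p$ boundedness fails on a smooth domain that is not pseudoconvex [1], on smooth worm domains [3], and on certain nonsmooth Hartogs domains [23]. None of these is convex. B\'ekoll\'e and Bonami [4] showed that it fails for large $p$ on the Lie ball and on the tube over the light cone in dimension $n\ge3$, which are convex but not smooth. A survey is given in [24].

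Let us describe the proof of Theorem 1.1. In [20, \S\S2--3], a Fourier transform in the variables of invariance turns the equation into a Schr\"odinger equation with potential $t^m|\xi|^2$. Weighted integrals of its positive Green function are bounded uniformly in the frequency, and the dyadic frequency shells are then summed. We follow this scheme on $\{\Im w>F(z)\}$, transforming in $\Re w$. The shell $\la\sim\La$ is governed by the Green function of $-\Delta+\frac\La4\Delta F$. For $F=|\Re z|^{m+2}$, the potential is of the kind treated in [20].

Two new ingredients are needed for general $F$. The Bessel function asymptotics of [20] are replaced by a supersolution built from the affine minorants of $F$. The differentiation in the frequency variable is replaced by the Feynman--Kac--It\^o formula, which bounds a whole shell at once. The link between weighted $\bar\p$ problems in one variable and Schr\"odinger operators goes back to Christ [7] and Berndtsson [5]. Finally, we pass from the models to a bounded domain by rescaling, in the spirit of L. Simon's proof of the Schauder estimates [22]. The $C^1$ assumption is used only to show that every boundary blow-up is such a model.

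In \S2 we collect facts on convex domains and their kernels. The Green function estimate is proved in \S3 and applied to the model domains in \S4. Theorems 1.1 and 1.2 are proved in \S5 and \S6.

\section{Some preliminaries and the stability of Bergman kernels}

Functions on a domain are extended by zero, and $B_R$ is the ball of radius $R$ about the origin. If $A$ is a complex affine bijection, then $K_{A\O}(AZ,AW)=|\det A|^{-2}K_\O(Z,W)$. Hence $M_\ve(A\O,AZ)=M_\ve(\O,Z)$ and $P_{A\O}(f\circ A^{-1})=(P_\O f)\circ A^{-1}$. We also recall that $\ka_\O$ decreases as $\O$ grows.

A {\it frame} for a convex domain $\O\subset\C^n$ is a complex affine bijection $\ell=(\ell_1,\dots,\ell_n)$ of $\C^n$ with $\Re\ell_i>0$ on $\O$. Comparison with a product of half-planes gives
$$
\ka_\O\ge|\det\ell|^2\prod_{i=1}^n\frac1{4\pi(\Re\ell_i)^2}>0.\eqno(2.1)
$$
For $\eta>0$, the holomorphic function $g_{\ell,\eta}=\prod_i(1+\eta\ell_i)^{-3}$ satisfies
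$$
|g_{\ell,\eta}(Z)|\le1,\qquad |g_{\ell,\eta}(Z)|\le C_\eta(1+|Z|)^{-3}\qquad(Z\in\O),\eqno(2.2)
$$
uniformly for $\ell$ in a compact set of affine bijections.

For convex domains, $\O_j\to\O$ means two things. Each compact subset of $\O$ lies in $\O_j$ for large $j$, and each compact set disjoint from $\overline\O$ misses $\O_j$ for large $j$. By Blaschke's selection theorem, a sequence of convex domains containing a fixed ball has a convergent subsequence.

We call a convex domain in $\C^2$ {\it normalized} if it contains $\{|\zeta_1|+|\zeta_2|<1\}$ and has the frame $(1-\zeta_1,\,1-a\zeta_1-\zeta_2)$ for some $|a|\le1$. Limits of normalized domains are normalized. The next lemma is a standard form of Frankel's normalization [9].

\medskip
{\bf Lemma 2.1.} {\it Let $\O\subset\C^2$ be a bounded convex domain, let $Z\in\O$, and let $Z+e_1$ be a boundary point nearest to $Z$. There is a vector $e_2$, Hermitian orthogonal to $e_1$ and with $|e_2|\ge|e_1|$, such that $\O$ is normalized in the coordinates $Z+\zeta_1e_1+\zeta_2e_2$.}

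\medskip
{\bf Proof.} Let $Z+e_2$ be a nearest boundary point on the complex line through $Z$ orthogonal to $e_1$. Then $\O$ contains the unit discs of both axes, and hence their convex hull. The supporting hyperplane at $Z+e_1$ is tangent to the inscribed ball, so $\Re\zeta_1<1$ on $\O$. A supporting hyperplane at $Z+e_2$ gives $\Re(a\zeta_1+b\zeta_2)<\Re b$ on $\O$, with $\Re b>0$. Testing on the two discs gives $|b|\le\Re b$ and $|a|\le\Re b$. Thus $b>0$, and we divide by $b$.\hfill$\square$

\medskip
We shall need the following version of Ramadanov's theorem [19].

\medskip
{\bf Lemma 2.2.} {\it Let $\O_j\to\O$ in $\C^n$, and suppose that the $\O_j$ have frames $\ell^j$ converging to an affine bijection $\ell$. Then, for each $W\in\O$, $K_{\O_j}(\cdot,W)\to K_\O(\cdot,W)$ in $L^2(\C^n)$ and pointwise on $\O$. In particular,}
$$
M_\ve(\O,Z)\le\liminf_{j\to\infty}M_\ve(\O_j,Z)\qquad(Z\in\O).\eqno(2.3)
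$$

{\bf Proof.} We may assume $0\in\O$. We first show that every $f\in A^2(\O)$ is the $L^2(\C^n)$ limit of functions $f_j\in A^2(\O_j)$.

Fix $r\in(0,1)$, $\eta>0$ and $R>1$. Choose $\chi_R\in C_c^\infty(B_{2R})$ with $0\le\chi_R\le1$, $\chi_R=1$ on $B_R$ and $|\nabla\chi_R|\le C/R$. For large $j$ we have $\O_j\cap B_{2R}\subset r^{-1}\O$. So $u_j=\chi_R\,g_{\ell^j,\eta}\,f(r\,\cdot)$ is smooth on $\O_j$, and (2.2) gives $\|\bar\p u_j\|_2\le CR^{-4}$, with $C$ independent of $j$ and $R$.

The function $\sum_i|1+\ell^j_i|^{-2}$ takes values in $[0,n]$ on $\O_j$, and its complex Hessian is at least $c(1+|Z|)^{-4}$. H\"ormander's $L^2$ theorem [12] with this weight gives $v_j$ on $\O_j$ such that
$$
\bar\p v_j=\bar\p u_j,\qquad\|v_j\|_2\le CR^2\|\bar\p u_j\|_2\le CR^{-2}.
$$
Then $u_j-v_j\in A^2(\O_j)$, and $u_j\to\chi_Rg_{\ell,\eta}f(r\,\cdot)1_\O$ in $L^2$. Letting $R\to\infty$, then $\eta\to0$, then $r\to1$, we obtain the $f_j$ by a diagonal argument.

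The functions $K_{\O_j}(\cdot,W)$ are bounded in $L^2$, since the $\O_j$ eventually contain a fixed ball about $W$. Any weak limit point $h$ lies in $A^2(\O)$, and $\langle f,h\rangle=\lim f_j(W)=f(W)$ for all $f\in A^2(\O)$. Hence $h=K_\O(\cdot,W)$. By the mean value property, the weak convergence implies pointwise convergence on $\O$. In particular the squared norms $\ka_{\O_j}(W)$ tend to $\ka_\O(W)$, so the convergence is strong. Fatou's lemma gives (2.3).\hfill$\square$

\medskip
{\bf Lemma 2.3.} {\it Let $\O\subset\C^2$ be normalized, with frame $\ell$ as in the definition, and let $0<\ve<\frac18$. Then $\|g_{\ell,\eta}\ka_\O^\ve\|_{L^2(\O)}\le C(\ve,\eta)$. If $\O$ is also bounded, then $\ka_\O^\ve\in L^2(\O)$.}

\medskip
{\bf Proof.} Let $d$ be the distance to $\p\O$. Then $\ka_\O\le Cd^{-4}$. Since $B_{1/2}\subset\O$, convexity gives $d\ge\theta/2$ on $(1-\theta)\O$ for $0<\theta<1$. Therefore
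$$
|\{d<\theta/2\}\cap\O\cap B_R|\le\big(1-(1-\theta)^4\big)|\O\cap B_R|\le C\theta R^4 .
$$
As $8\ve<1$, it follows that $\int_{\O\cap B_R}\ka_\O^{2\ve}\le C_\ve R^4$. Now use (2.2) and sum over dyadic $R$.\hfill$\square$

\section{Weighted estimates for the Green function of $-\Delta+\Delta\Phi$}

In this section $\Phi\in C^\infty(\C)$ is convex and $\Delta\Phi>0$. No constant depends on $\Phi$. Put
$$
E_z(x)=\Phi(x)-\Phi(z)-\nabla\Phi(z)\cdot(x-z)\ge0 .
$$
Let $\rho(z)=\rho_\Phi(z)\in(0,\infty)$ be the radius of the largest disc about $z$ on which $E_z\le1$. Let $D_z$ be the disc about $z$ of radius $\rho(z)/4$. A {\it minorant} is a real affine function $a\le\Phi$, and we write $\psi_a=1+\Phi-a\ge1$.

\medskip
{\bf Lemma 3.1.} {\it (i) $|\nabla E_z(x)|\le2/\rho(z)$ for $|x-z|\le\rho(z)/2$, and $\frac14\rho(z)\le\rho(x)\le4\rho(z)$ for $x\in D_z$.

(ii) $\mu^{-1}\rho_\Phi\le\rho_{\mu\Phi}\le\rho_\Phi$ for $\mu\ge1$.

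(iii) Any two minorants satisfy $|\nabla a-\nabla b|\,\rho\le\psi_a+\psi_b$ on $\C$.

(iv) For each $z$ there are minorants $a,b$ with $\psi_a(z)\le2$, $\psi_b(z)\le2$ and $|\nabla a-\nabla b|\ge1/\rho(z)$.}

\medskip
{\bf Proof.} (i) The gradient bound holds because $E_z$ is convex and $0\le E_z\le1$ on the disc of radius $\rho(z)$. For $x\in D_z$ and $|y-x|\le\rho(z)/4$, it gives $E_x(y)\le4|y-x|/\rho(z)\le1$. Thus $\rho(x)\ge\rho(z)/4$. If $\rho(x)\ge\rho(z)$, then $z\in D_x$, and so $\rho(z)\ge\rho(x)/4$.

(ii) By convexity, $E_z(z+h/\mu)\le E_z(z+h)/\mu$. This gives the first inequality, and the second is clear.

(iii) On the disc of radius $\rho(z)$ about $z$ we have $a(x)\le\Phi(z)+\nabla\Phi(z)\cdot(x-z)+1$. Maximizing over $x$ gives $\rho(z)|\nabla a-\nabla\Phi(z)|\le\psi_a(z)$. Add the same bound for $b$.

(iv) Choose $x$ with $|x-z|=\rho(z)$ and $E_z(x)=1$. Let $a$ and $a'$ be the tangent planes of $\Phi$ at $z$ and $x$. Put $m=(\nabla a'-\nabla a)\cdot(x-z)$. Then $m\ge E_z(x)=1$ and $\Phi(z)-a'(z)=m-1$. The minorant $b=a+(a'-a)/m$ satisfies $\psi_b(z)\le2$ and $(\nabla b-\nabla a)\cdot(x-z)=1$, while $\psi_a(z)=1$.\hfill$\square$

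\medskip
Let $X_\tau$ be the planar Brownian motion generated by $\Delta$. The Green operator of $-\Delta+\Delta\Phi$ is
$$
Gf(x)=\int_0^\infty\mathbb E_x\Big[e^{-\int_0^\tau\Delta\Phi(X_u)\,du}f(X_\tau)\Big]d\tau .\eqno(3.1)
$$
With $dA$ denoting area measure, we define
$$
Q(z,z')=\frac{|D_z\cap D_{z'}|}{\rho(z)^2\rho(z')^2}+\frac1{\rho(z)^3\rho(z')^3}\int_{D_z}G1_{D_{z'}}\,dA.\eqno(3.2)
$$

{\bf Theorem 3.2.} {\it For $0<\sigma<1$,}
$$
G(\rho^{-1-\sigma})\le C_\sigma\rho^{1-\sigma},\qquad\int_\C Q(z,z')\rho(z')^{-\sigma}dA(z')\le C_\sigma\rho(z)^{-\sigma}.\eqno(3.3)
$$

{\bf Proof.} Put $\gamma=1-\sigma$.

\smallskip
{\bf Step 1. A family of supersolutions.} Given minorants $a,b$ with different slopes, set
$$
\psi_1=\tfrac13(2\psi_a+\psi_b),\quad\psi_2=\tfrac13(\psi_a+2\psi_b),\quad q=\tfrac13|\nabla a-\nabla b|,\quad R=\frac{\sqrt{\psi_1\psi_2}}q .
$$
Then $\psi_i\ge1$, $\Delta\psi_i=\Delta\Phi$, $\frac12\le\psi_1/\psi_2\le2$ and $|\nabla\psi_1-\nabla\psi_2|=q$. By Lemma 3.1(iii), $3q\rho\le\psi_1+\psi_2\le3\sqrt{\psi_1\psi_2}$. Thus $R\ge\rho$ on $\C$.

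Put $\alpha_i=\nabla\psi_i/\psi_i$ and $S=|\alpha_1|^2+|\alpha_2|^2$. We compute
$$
\frac{\Delta R^\gamma}{R^\gamma}=\frac\gamma2\Big(\frac{\Delta\Phi}{\psi_1}+\frac{\Delta\Phi}{\psi_2}-S\Big)+\frac{\gamma^2}4|\alpha_1+\alpha_2|^2\le\Delta\Phi-\frac{\gamma(1-\gamma)}2S .
$$
Moreover $q\le\psi_1|\alpha_1|+\psi_2|\alpha_2|\le2\sqrt{\psi_1\psi_2S}$, that is, $S\ge1/(4R^2)$. Therefore
$$
(-\Delta+\Delta\Phi)R^\gamma\ge c\,R^{\gamma-2},\qquad c=\gamma(1-\gamma)/8.\eqno(3.4)
$$

{\bf Step 2. Passage to the infimum.} By Lemma 3.1(iv), for each $z$ some member of this family has $R(z)\le6\rho(z)$. By continuity and Lemma 3.1(i), it satisfies $R\le28\rho$ near $z$. So there is a sequence $R_1,R_2,\dots$ in the family with
$$
\rho\le\inf_iR_i\le28\rho .\eqno(3.5)
$$
Let $U_N=\min_{i\le N}R_i$, a positive locally Lipschitz function. On a disc, let $v$ be the classical solution of $(-\Delta+\Delta\Phi)v=c\,U_N^{\gamma-2}$ with zero boundary values.

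Suppose that $v-U_N^\gamma$ has a positive maximum, necessarily at an interior point $x$. Choose $i\le N$ with $U_N(x)=R_i(x)$. Then $v-R_i^\gamma$ also has a positive maximum at $x$, so $(-\Delta+\Delta\Phi)(v-R_i^\gamma)(x)>0$. This contradicts (3.4). Hence $v\le U_N^\gamma$.

Letting the disc increase to $\C$ gives $c\,G(U_N^{\gamma-2})\le U_N^\gamma$. As $N\to\infty$, monotone convergence and (3.5) give the first inequality in (3.3).

\smallskip
{\bf Step 3. The kernel $Q$.} If $x\in D_{z'}$, then $\rho(z')$ is comparable to $\rho(x)$ and $|z'-x|\le\rho(x)$. Hence
$$
\int_\C1_{D_{z'}}(x)\rho(z')^{-k-\sigma}dA(z')\le C\rho(x)^{2-k-\sigma}\qquad(k=2,3).
$$
The second integral in (3.3) is therefore at most
$$
C\rho(z)^{-2}\int_{D_z}\rho^{-\sigma}dA+C\rho(z)^{-3}\int_{D_z}G(\rho^{-1-\sigma})\,dA\le C_\sigma\rho(z)^{-\sigma}.
$$
\hfill$\square$

\section{Weighted estimates for the Bergman kernel in rigid convex domains}

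We call a convex domain in $\C^2$ {\it rigid} if it has a frame and is mapped into itself by all translations $(z,w)\mapsto(z,w+c)$ with $\Im c\ge0$.

\medskip
{\bf Theorem 4.1.} {\it For $0<\ve<\frac14$ there is a constant $C_\ve$ such that $M_\ve(\O,Z)\le C_\ve$ for every rigid convex domain $\O\subset\C^2$ and every $Z\in\O$.}

\medskip
{\bf Proof.} In this proof, $\lesssim$ and $\approx$ involve constants that depend only on $\ve$.

\smallskip
{\bf Step 1. Reduction to a smooth boundary.} We have $\overline\O=\{\Im w\ge F(z)\}$, where $F:\C\to(-\infty,+\infty]$ is convex and lower semicontinuous. The value $-\infty$ does not occur, because $\overline\O$ contains no complex line. Write $F=\sup_ia_i$ with countably many real affine functions $a_i$. Since $\O$ is not a half-space, we may assume that $a_1$ and $a_2$ have different slopes.

Mollify $\max_{i\le j}a_i$ with a radial kernel, so that it increases by at most $1/j$, and add $|z|^2/j$. Call the result $F_j$. Then $\{\Im w>F_j(z)\}\to\O$. For $j\ge2$, these domains have the common frame
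$$
\ell_i=-iw-A_i(z),\qquad A_i\text{ holomorphic and affine},\quad\Re A_i=a_i\quad(i=1,2).\eqno(4.1)
$$
By (2.3) we may thus assume that $\O=\{\Im w>F(z)\}$, with $F\in C^\infty(\C)$ convex and $\inf\Delta F>0$. We write
$$
Z=(z,w),\qquad w=t+i(F(z)+s),\qquad t\in\R,\ s>0,
$$
so that $dV=dA(z)\,dt\,ds$, and similarly for $Z'$. We also put $K=K_\O$, $\ka=\ka_\O$ and $\rho_\la=\rho_{\la F}$.

\smallskip
{\bf Step 2. The kernel on the diagonal.} We claim that
$$
\ka(Z)\approx\big(s\,\rho_{1/s}(z)\big)^{-2}.\eqno(4.2)
$$
Let $T_z(x)=F(z)+2\p F(z)(x-z)$. This function is holomorphic, and its real part is the tangent plane of $F$ at $z$. By convexity, $F-\Re T_z\le s/2$ on the disc of radius $\frac12\rho_{1/s}(z)$ about $z$. So $\O$ contains the sheared bidisc
$$
\big\{(x,y):\ |x-z|<\tfrac12\rho_{1/s}(z),\ |y-w-i(T_z(x)-F(z))|<\tfrac s2\big\},
$$
which gives the upper bound. For the lower bound, apply Lemma 3.1(iv) to $\Phi=F/s$, and form the frame (4.1) from $sa$ and $sb$. Then $\Re\ell_i(Z)\le2s$ and $|\det\ell|\ge s/\rho_{1/s}(z)$, and (2.1) applies.

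\smallskip
{\bf Step 3. The partial Fourier transform.} By the Paley--Wiener theorem in $w$, the space $A^2(\O)$ consists of the functions $\int_0^\infty e^{i\la w}f_\la(z)\,d\la$ with $f_\la$ entire and finite squared norm $\pi\int_0^\infty\|e^{-\la F}f_\la\|_2^2\,d\la/\la$. This gives the known formula (see [11])
$$
K(Z,Z')=\frac1\pi\int_0^\infty\la\,e^{i\la(t-t')}e^{-\la(s+s')}\,\Pi_\la(z,z')\,d\la .\eqno(4.3)
$$
Here $\Pi_\la(z,z')$ is the kernel of the orthogonal projection $\Pi_\la$ of $L^2(\C)$ onto the null space of $\mathcal D_\la=e^{-\la F}\bar\p\,e^{\la F}$, and $\bar\p=\p/\p\bar z$.

Put $\mathbf A=(-\p_2F,\p_1F)$, a divergence free field. A computation gives
$$
H_\la:=4\mathcal D_\la\mathcal D_\la^*=(-i\nabla-\la\mathbf A)^2+\la\Delta F .
$$
This operator is essentially self-adjoint on $C_c^\infty(\C)$, and it is bounded below by $\la\inf\Delta F>0$. Hence
$$
\Pi_\la=I-4\mathcal D_\la^*H_\la^{-1}\mathcal D_\la\quad\text{on }C_c^\infty(\C).\eqno(4.4)
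$$
The Feynman--Kac--It\^o formula [21, \S15], integrated in time, states that
$$
H_\la^{-1}f(x)=\int_0^\infty\mathbb E_x\big[e^{-i\la\Theta_\tau-\la Y_\tau}f(X_\tau)\big]\,d\tau,\eqno(4.5)
$$
where $\Theta_\tau=\int_0^\tau\mathbf A(X_u)\cdot dX_u$ and $Y_\tau=\int_0^\tau\Delta F(X_u)\,du\ge0$. The point is that $\Theta_\tau$ and $Y_\tau$ are real and do not depend on $\la$.

\smallskip
{\bf Step 4. Estimate of one frequency shell.} Fix $\beta\in C_c^\infty((\frac12,2))$ with $\sum_\La\beta(\la/\La)=1$ for $\la>0$, where $\La$ runs through $2^{\mathbb Z}$. Let $K_\La$ be the integral (4.3) with the factor $\beta(\la/\La)$ inserted. Apply \S3 to $\Phi=\La F/4$. In this step $\rho$, $E_z$, $D_z$ and $G$ refer to this $\Phi$, and $Q_\La$ is the kernel (3.2). We shall prove
$$
\int_\R|K_\La(Z,Z')|\,dt'\lesssim\La\,e^{-\La(s+s')/4}\,Q_\La(z,z').\eqno(4.6)
$$

Choose $\chi_z\in C_c^\infty(D_z)$, real and radial about $z$, with integral $1$, $|\chi_z|\lesssim\rho(z)^{-2}$ and $|\nabla\chi_z|\lesssim\rho(z)^{-3}$. For $\La/2\le\la\le2\La$ put
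$$
\varphi_z=\chi_z\,e^{\la(F-\overline{T_z})}=\chi_z\exp\Big(\frac{4\la}\La E_z+i\la\Im T_z\Big).
$$
If $\mathcal D_\la u=0$, then $e^{\la(F-T_z)}u$ is holomorphic and equals $u(z)$ at $z$. So $u(z)=\langle u,\varphi_z\rangle$ by the mean value property. With (4.4), this gives
$$
\Pi_\la(z,z')=\langle\Pi_\la\varphi_{z'},\varphi_z\rangle=\langle\varphi_{z'},\varphi_z\rangle-4\langle H_\la^{-1}\mathcal D_\la\varphi_{z'},\mathcal D_\la\varphi_z\rangle.\eqno(4.7)
$$
In particular $|\Pi_\la(z,z')|\lesssim(\rho_\la(z)\rho_\la(z'))^{-1}$. By Lemma 3.1(ii), the integral (4.3) therefore converges absolutely. Next,
$$
\mathcal D_\la\varphi_z=\Big(\bar\p\chi_z+\frac{8\la}\La\chi_z\,\bar\p E_z\Big)\exp\Big(\frac{4\la}\La E_z+i\la\Im T_z\Big).\eqno(4.8)
$$
On $D_z$ we have $0\le E_z\le1$, and Lemma 3.1(i) gives $|\bar\p\chi_z|+|\chi_z\bar\p E_z|\lesssim\rho(z)^{-3}$.

We use the following elementary bound. For $k\in\{1,2,3\}$, $\theta\in\R$ and $b\ge-8/\La$,
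$$
\int_\R\Big|\int\beta\Big(\frac\la\La\Big)\Big(\frac\la\La\Big)^ke^{i\la(\theta-t')-\la b}\,d\la\Big|\,dt'\lesssim e^{-\La b/4}.\eqno(4.9)
$$
Indeed, the left side is the $L^1$ norm of the Fourier transform of $\mu\mapsto\beta(\mu)\mu^ke^{-\mu\La b}$. This function is supported in $[\frac12,2]$, and its $C^2$ norm is $\lesssim e^{-\La b/4}$.

Insert (4.5) and (4.8) in the last term of (4.7), and call $x$ the integration variable of the inner product. For fixed $x$, $\tau$ and Brownian path, the contribution to $K_\La$ is a linear combination of the three inner integrals in (4.9), with $\theta$ real and
$$
b=s+s'+Y_\tau-\frac4\La\big(E_z(x)+E_{z'}(X_\tau)\big).
$$
The coefficients do not depend on $t'$, and they are bounded by
$$
C\La\,\rho(z)^{-3}\rho(z')^{-3}\,1_{D_z}(x)\,1_{D_{z'}}(X_\tau).
$$
Where they do not vanish, $b\ge s+s'+Y_\tau-8/\La$. Also $\La Y_\tau/4=\int_0^\tau\Delta\Phi(X_u)\,du$. By (4.9), Minkowski's inequality and (3.1), this term contributes to the left side of (4.6) at most
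$$
C\La\,e^{-\La(s+s')/4}\rho(z)^{-3}\rho(z')^{-3}\int_{D_z}G1_{D_{z'}}\,dA .
$$
The term $\langle\varphi_{z'},\varphi_z\rangle$ is treated in the same way, with $k=1$ and $b=s+s'-4(E_z(x)+E_{z'}(x))/\La$. It produces the first term of (3.2). This proves (4.6).

\smallskip
{\bf Step 5. Summation of the shells.} By (4.2) and Lemma 3.1(ii),
$$
\ka(Z')^\ve\lesssim(s')^{-2\ve}\big(1+(\La s')^{-2\ve}\big)\rho_{\La/4}(z')^{-2\ve},\qquad\rho_{\La/4}(z)^{-1}\le(1+\La s)\rho_{1/s}(z)^{-1}.
$$
We now use (4.6) and Theorem 3.2 with $\sigma=2\ve$. Since $4\ve<1$, the integral in $s'$ converges, and
\begin{align*}
\int_\O|K(Z,Z')|\ka(Z')^\ve dV(Z')
&\lesssim\sum_\La\La^{2\ve}e^{-\La s/4}\rho_{\La/4}(z)^{-2\ve}\\
&\lesssim\rho_{1/s}(z)^{-2\ve}\sum_\La\La^{2\ve}(1+\La s)^{2\ve}e^{-\La s/4}\\
&\lesssim\big(s\rho_{1/s}(z)\big)^{-2\ve}\approx\ka(Z)^\ve .
\end{align*}
The theorem follows.\hfill$\square$

\section{Proof of Theorem 1.1}

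Fix $0<\ve<\frac18$. Choose uniformly bounded, strongly convex domains $\O_j$ with $C^\infty$ boundary such that $\O_j\to\O$. They have a common frame. By (2.3), the first assertion of the theorem follows if
$$
\liminf_{j\to\infty}\ \sup_{Z\in\O_j}M_\ve(\O_j,Z)<\infty.\eqno(5.1)
$$
Suppose that (5.1) fails. We pass to subsequences without changing notation.

\smallskip
{\bf Step 1. Rescaling.} We may assume that $\sup_ZM_\ve(\O_j,Z)>j$. So there is $f_j\in C_c^\infty(\O_j)$ with
$$
\sup\ka_{\O_j}^{-\ve}|P_{\O_j}f_j|>j\sup\ka_{\O_j}^{-\ve}|f_j| .
$$
The left side is finite. Indeed, $\ka_{\O_j}\ge|\O_j|^{-1}$, and on a smooth strongly pseudoconvex domain the kernel is smooth on $\overline\O_j\times\O_j$ by Kerzman's theorem [13]. Choose $Z_j\in\O_j$ at which half of this supremum is exceeded.

Use the coordinates of Lemma 2.1 at $Z_j$, and multiply $f_j$ by a constant. We obtain normalized domains $\O_j'$, with frames $\ell^j$, kernels $K_j$ and diagonals $\ka_j$. We also obtain functions $f_j'$ and $u_j=P_{\O_j'}f_j'$ such that
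$$
|u_j|\le\ka_j^\ve,\qquad|u_j(0)|\ge\tfrac12\ka_j(0)^\ve,\qquad|f_j'|\le j^{-1}\ka_j^\ve .\eqno(5.2)
$$
We may assume that $\ell^j\to\ell$ and $\O_j'\to\O_\infty$, where $\O_\infty$ is normalized with frame $\ell$. Denote its kernel and diagonal by $K_\infty$ and $\ka_\infty$. By Montel's theorem and Lemma 2.2, we may also assume that $u_j\to u$ locally uniformly on $\O_\infty$, where $u$ is holomorphic and
$$
|u|\le\ka_\infty^\ve,\qquad u(0)\ne0.\eqno(5.3)
$$

{\bf Step 2. The limit domain.} We claim that
$$
\int_{\O_\infty}|K_\infty(0,W)|\,\ka_\infty(W)^\ve\,dV(W)<\infty.\eqno(5.4)
$$
Let $Z_j^*=Z_j+\delta_j\nu_j$, with $|\nu_j|=1$, be the nearest boundary point used in Lemma 2.1. We may assume that $\delta_j$ converges.

\smallskip
{\bf Case 1. $\lim\delta_j>0$.} The domains $\O_j'$ are then uniformly bounded. So $\O_\infty$ is bounded, and (5.4) follows from Lemma 2.3 and the Cauchy--Schwarz inequality.

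\smallskip
{\bf Case 2. $\delta_j\to0$.} We may assume that $Z_j^*\to Z^*\in\p\O$ and $\nu_j\to\nu$. Then $\nu$ is normal to a supporting hyperplane of $\O$ at $Z^*$. As $\p\O$ is $C^1$, $\nu$ is the outer unit normal there.

Let $\Re\zeta_1<1$. Then $Z^*+r(\zeta_1-1)\nu\in\O$ for some $r>0$. Hence $Z_j^*+r(\zeta_1-1)\nu_j\in\O_j$ for large $j$. By convexity, $Z_j^*+\delta_j(\zeta_1-1)\nu_j\in\O_j$ for large $j$, which means that $(\zeta_1,0)\in\O_j'$.

Thus $\overline\O_\infty$ contains the half-plane $\{\Re\zeta_1\le1,\ \zeta_2=0\}$. Being convex, $\O_\infty$ is mapped into itself by all translations $\zeta_1\mapsto\zeta_1+c$ with $\Re c\le0$. So it is rigid in the coordinates $z=\zeta_2$, $w=-i\zeta_1$. Theorem 4.1 gives (5.4).

\smallskip
{\bf Step 3. The contradiction.} Fix $\eta>0$, and put $g_j=g_{\ell^j,\eta}$ and $g=g_{\ell,\eta}$. Since $g_jK_j(\cdot,0)\in A^2(\O_j')$,
$$
\langle\bar g_ju_j,K_j(\cdot,0)\rangle=\langle\bar g_jf_j',K_j(\cdot,0)\rangle .
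$$
By (5.2) and Lemma 2.3, the right side tends to $0$. The functions $\bar g_ju_j$ are bounded in $L^2(\C^2)$ and converge almost everywhere to $\bar gu$, so they converge weakly. By Lemma 2.2, $K_j(\cdot,0)\to K_\infty(\cdot,0)$ strongly. This proves the first of the identities
$$
\int_{\O_\infty}K_\infty(0,\cdot)\,\bar g\,u\,dV=0,\qquad\int_{\O_\infty}K_\infty(0,\cdot)\,g\,u\,dV=g(0)u(0).
$$
The second holds because $gu\in A^2(\O_\infty)$, by Lemma 2.3.

Now let $\eta\to0$. Then $g\to1$ pointwise and $|g|\le1$. By (5.3), (5.4) and dominated convergence, the two integrals have the same limit. Hence $u(0)=0$, contrary to (5.3). This proves (5.1).

\smallskip
Finally, let $1<p<\infty$ and $p'=p/(p-1)$. Choose $\theta>0$ with $\theta\max(p,p')<\frac18$, and put $h=\ka_\O^\theta$. We have shown that
$$
\int_\O|K_\O(Z,W)|\,h(W)^q\,dV(W)\le Ch(Z)^q\qquad\text{for }q=p\text{ and }q=p' .
$$
Since $|K_\O|$ is symmetric, Schur's test shows that it defines a bounded operator on $L^p(\O)$. The same test applied to Theorem 4.1 proves the statement in Remark 1.2.\hfill$\square$

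\section{Proof of Theorem 1.2}

{\bf Part 1. A convex domain in $\C^2$ with corners.} The obstruction here is a zero of a one-dimensional transform, as in Barrett's analysis of the worm domain [2]. Let $\theta=3\pi/8$ and
$$
S=\{z=re^{i\phi}:\ 0<r<1,\ |\phi|<\theta\},\qquad\O=\{(z,w):\ z\in S,\ |w|<\Re z\}.
$$
This domain is bounded and convex. Consider the real function
$$
I(\mu)=\int_{-\theta}^\theta e^{i\mu\phi}\cos^2\phi\,d\phi\qquad(\mu\in\R).
$$
We have $I(0)>0$. Since $\int_{-\pi/2}^{\pi/2}\cos^2\phi\cos4\phi\,d\phi=0$ and $\cos4\phi>0$ on $(\theta,\pi/2)$, we also have $I(4)<0$. Fix a zero $\mu\in(0,4)$ of $I$, and put $\sigma=\frac\mu2-2\in(-2,0)$. Define
$$
v(z)=2i\,r^{\sigma+3}e^{-i(\sigma+3)\phi}\int_{-\theta}^\phi e^{i\mu\tau}\cos^2\tau\,d\tau .
$$
Then $v$ is Lipschitz on $\overline S$ and vanishes on both straight sides. From $\p_z=\frac12e^{-i\phi}(\p_r-\frac ir\p_\phi)$ we obtain $\p_zv=(\Re z)^2z^\sigma$.

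Let $\chi$ be a smooth function of $r$, equal to $1$ near $r=0$ and to $0$ for $r\ge\frac12$. The function
$$
f=(1-\chi)z^\sigma-(\Re z)^{-2}v\,\p_z\chi
$$
is bounded on $\O$, and $z^\sigma-f=(\Re z)^{-2}\p_z(\chi v)$. If $h$ is holomorphic near $\overline\O$, we integrate first in $w$ and then by parts, to get
$$
\int_\O(z^\sigma-f)\,\bar h\,dV=\pi\int_S\p_z(\chi v)\,\overline{h(z,0)}\,dA=0 .
$$
Such functions $h$ are dense in $A^2(\O)$, by dilation about an interior point. Moreover,
$$
\int_\O|z^\sigma|^p\,dV=c\int_0^1r^{\sigma p+3}\,dr .
$$
This is finite for $p=2$, so $P_\O f=z^\sigma$. It is infinite for $p\ge4/|\sigma|$. This proves (i).

\medskip
{\bf Part 2. A smooth convex domain in $\C^n$, $n\ge3$.} We construct a domain that has the tube over the light cone as a rescaling limit. Write $z=x+iy$ and $y=(y',y_n)$.

Let $\omega$ be a smooth convex function with $\omega(r)=0$ for $r\le\frac12$ and $\omega(r)=r-1$ for $r\ge\frac32$. Then $r-1\le\omega(r)\le r$ for $r\ge0$. Put $t_j=1/j!$ and, for $j\ge2$,
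$$
m_j=e^{-j!},\quad r_j=\sqrt{t_jt_{j-1}},\quad\delta_j=m_jr_j,\quad f(r)=\sum_{i\ge2}m_it_i\,\omega(r/t_i).
$$
The function $f(|y'|)$ is convex. It is smooth, because each term vanishes near $y'=0$ and $\sum_im_it_i^{-k}<\infty$ for all $k$. Furthermore,
$$
\delta_j^{-1}f(r_ju)\ge u-1,\qquad\delta_j^{-1}f(r_ju)\to u\quad\text{locally uniformly for }u\ge0.\eqno(6.1)
$$
To see this, note that the term $i=j$ lies between $u-t_j/r_j$ and $u$. The terms $i>j$ add up to at most $u\sum_{i>j}m_i/m_j$. For bounded $u$, the terms $i<j$ vanish when $j$ is large.

Since $jr_j\to0$, we can choose a smooth even function $g$, vanishing to infinite order at $0$, such that $g''>0$ away from $0$, $g(r)\ge r^2$ for large $r$, and $g(jr_j)\le\delta_j/j$ for large $j$. It suffices to take $g''$, near $0$, to be a sum of dyadic bumps with small enough coefficients. Define
$$
\O=\{z\in\C^n:\ y_n>f(|y'|)+g(|z|)\}.
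$$
The defining function is smooth and convex, it takes negative values, and its Hessian is positive definite away from $0$. So $\O$ is a bounded convex domain with $C^\infty$ boundary, strongly convex except at the origin.

Let $\O_j$ be the image of $\O$ under $z\mapsto(z'/r_j,\,z_n/\delta_j)$. By (6.1) and the choice of $g$,
$$
\O_j\to T=\{y_n>|y'|\},\qquad\O_j\subset\{y_n+1>|y'|\}.
$$
The inclusion provides a common frame, so Lemma 2.2 applies.

Suppose that $P_\O$ is bounded on $L^q$ for some $1<q\le\frac{3n-2}{2n}$. Then each $P_{\O_j}$ has the same norm on $L^q$. Let $e=(0,\dots,0,1)$, and let $\varphi\in C_c^\infty(T)$ be radial about $ie$ with integral $1$. For large $j$ we have $P_{\O_j}\varphi=K_{\O_j}(\cdot,ie)$. By Lemma 2.2 and Fatou's lemma, $K_T(\cdot,ie)\in L^q(T)$.

This is impossible, as was found in [4]; we recall the computation. With $N(\zeta)=\zeta_n^2-\zeta_1^2-\dots-\zeta_{n-1}^2$, one has $K_T(z,ie)=c_nN(y+e-ix)^{-n}$ (see [8]). Changing the variable $x$ by a Lorentz transformation and a dilation gives
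$$
\int_{\R^n}|N(y+e-ix)|^{-nq}dx=c\,N(y+e)^{n/2-nq},\qquad c\in(0,\infty].
$$
On the set $\{y_n\ge2,\ 0<y_n-|y'|<1\}$, the quantity $N(y+e)$ is comparable to $y_n$. Hence
$$
\int_T|K_T(z,ie)|^q\,dV\ge c'\int_2^\infty r^{n/2-nq}\,r^{n-2}\,dr=\infty .
$$
So $P_\O$ is unbounded on $L^q$ for $1<q\le\frac{3n-2}{2n}$. Since $P_\O$ is self-adjoint, it is also unbounded on $L^p$ for $p\ge\frac{3n-2}{n-2}$. This proves (ii).\hfill$\square$

\end{document}
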